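\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sit}[thm]{Situation}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
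\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}

\title{Lifting wildly ramified sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the lifting problem for $\ell$-adic sheaves on curves. Given a smooth proper curve in mixed characteristic, every constructible complex on the special fibre, however wildly ramified, is the complex of nearby cycles of a constructible complex on the geometric generic fibre. In contrast with the case of Galois covers, there is no obstruction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Grothendieck, a tamely ramified cover of a smooth curve in characteristic $p$ deforms to characteristic zero together with the curve \cite[Expos\'e XIII]{SGA1}. The corresponding question for wildly ramified Galois covers is known as the \emph{lifting problem}, and its answer depends on the group. Cyclic covers lift. This is the Oort conjecture, proved in degree $p$ in \cite{SOS} and in general by Obus--Wewers \cite{OW} and Pop \cite{Pop}. For most other inertia groups there are covers which do not lift (cf. \cite{Bertin}, \cite{CGH}), and the general theorem of Garuti \cite{Garuti} produces only a lift with singular special fibre. In this paper we study the \emph{linear} form of the problem, in which one asks to lift an $\ell$-adic sheaf instead of a cover. We show that it always has a solution.

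Let $C$ be a complete algebraically closed nonarchimedean field of characteristic $0$ whose residue field $k$ has characteristic $p>0$. Let $\mathcal{X}$ be a smooth proper connected curve over $C^\circ$ with generic fibre $X$ and special fibre $X_0$. Fix a prime $\ell\neq p$ and let $\Lambda$ be $\overline{\F}_\ell$ or $\Ql$. By a \emph{lift} of a complex on $X_0$ we mean a preimage under the nearby cycles functor
\begin{equation}\label{eq:psi}
R\Psi\colon D^b_c(X,\Lambda)\to D^b_c(X_0,\Lambda).
\end{equation}
By \cite[Theorem 4.1]{HS} this is the same as a universally locally acyclic extension to $\mathcal{X}$. Our main result is that \eqref{eq:psi} is essentially surjective (cf. Theorem \ref{thm:main}). Concretely, a point of Swan conductor $s$ breaks up in characteristic zero into one central singular point and further singular points whose drops in rank add up to exactly $s$ (cf. Proposition \ref{prop:local}). No smaller number is possible. The results quoted above give lifts of tame sheaves and of sheaves of rank one, and Garuti's theorem gives lifts of sheaves with finite monodromy up to an error with finite support. We are not aware of an earlier result for arbitrary wild monodromy. One cannot reduce to rank one by induction of representations, because the inertia group has primitive representations, such as the two-dimensional representation of $\mathrm{SL}_2(\F_3)$ when $p=2$.

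We pass through an intermediate object, which we call an \emph{exponential model}. It is a local system on a punctured $p$-adic disc which realizes the given Galois representation on the boundary and has an irregular singularity of the same rank and conductor at the centre. The sheaf which plays the role of the exponential, its Fourier transform and a principle of stationary phase for it are due to Ramero \cite{Ramero}. In rank one we use the polynomials underlying the exponentials of Matsuda \cite{Matsuda} and Pulita \cite{Pulita}. The idea of simplifying a local system by alternating twists and integral transforms comes from the algorithm of Katz \cite{KatzRigid} and its irregular version due to Deligne and Arinkin \cite{Arinkin}. Here it is applied locally, and the quantity which decreases is the $p$-adic valuation of the rank.

The paper is arranged as follows. In \S\ref{sec:discs} we explain how to glue local systems along residue discs and give a numerical criterion for a sheaf to be a lift (cf. Proposition \ref{prop:count}). In \S\ref{sec:exp} we prove a vanishing result for Ramero's sheaf and treat characters. Exponential models are introduced in \S\ref{sec:models}, where we also replace their irregular singularity by finitely many regular ones (cf. Proposition \ref{prop:trunc}). In \S\ref{sec:fourier} we show that they are preserved by the local Fourier transform (cf. Theorem \ref{thm:fourier}) and deduce that they always exist. The lifting theorem is proved in \S\ref{sec:lifting}.

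\section{Local systems on residue discs}\label{sec:discs}

We write $\F:=\overline{\F}_\ell$. Analytic spaces and their \'etale cohomology are those of Berkovich. We use freely that the stalks of $Rq_!$ are the compactly supported cohomology of the geometric fibres, as well as the comparison with the algebraic $Rq_!$, Poincar\'e duality, base change and the K\"unneth formula \cite[\S5.3, \S7.1, \S7.3, \S7.7]{Ber93}. A \emph{local system} is a locally constant sheaf of finite free modules. On a compact space an $\F$-local system is defined over a finite subfield. Statements about $\ell$-adic local systems on analytic spaces are to be read modulo every power of $\ell$.

Let $\D=\{|y|\leq 1\}$ and $B=\{|y|>1\}$ be the closed unit disc and its complement in $\A^{1,\an}$. Let $I$ be the absolute Galois group of $k((y^{-1}))$ and $P\subset I$ the wild inertia group.

Let $\lambda\colon X^{\an}\to X_0$ be the specialization map, and let $\eta$ be the unique point over the generic point of $X_0$. If $U\subseteq X_0$ is a nonempty open subset and $L$ is a local system on $U$, then lifting finite \'etale covers gives a local system $\lambda^*L$ on the compact domain $\lambda^{-1}(U)$. We recall that $R\Psi$ preserves constructibility \cite[Proposition 4.2.5]{Huber}. By \cite[\S4--5]{Ber94}, the complex $R\Psi\sF_{|U}$ depends only on the restriction of $\sF$ to $\lambda^{-1}(U)$, and over $U$ we have
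\begin{equation}\label{eq:tube}
\begin{gathered}
R\Gamma(\lambda^{-1}(U),\sF)=R\Gamma(U,R\Psi\sF),\\
R\Psi(\lambda^*L)=L,\qquad R\Psi(\sF\otimes\lambda^*L)=R\Psi\sF\otimes L.
\end{gathered}
\end{equation}

For each closed point $x\in X_0$ we fix a function on a neighbourhood of $x$ in $\mathcal{X}$ which vanishes at $x$ and is \'etale over $\A^1$, and we call it $y^{-1}$. It identifies $D_x:=\lambda^{-1}(x)$ with an open disc. If $c_x$ is the centre of this disc, then $D_x\smallsetminus\{c_x\}$ is identified with $B$, and the inertia group at $x$ with $I$.

\begin{defi}[germ]
A \emph{germ} is a local system on $\{1<|y|<\rho\}$ for some $\rho>1$, where we allow $\rho$ to be decreased.
\end{defi}

By \cite[Theorem 3.4.1]{Ber93}, finite \'etale covers of small neighbourhoods of $\eta$ are the same as finite \'etale algebras over its completed residue field. Every neighbourhood of $\eta$ contains an outer annulus of $D_x$. Thus $\lambda^*L$ has a germ in $D_x$, which depends only on its stalk at $\eta$ as a Galois module.

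\begin{lem}\label{lem:germ}
Let $L$ and $L'$ be local systems on $U$, with local representations $V$ and $V'$ at $x$. The module of morphisms from the germ of $\lambda^*L$ to the germ of $\lambda^*L'$ in $D_x$ is $\Hom_I(V,V')$.
\end{lem}

\begin{proof}
We may assume that the coefficient ring is finite and, passing to the internal Hom, that $L$ is trivial of rank one. Near $\eta$ the local system $\lambda^*L'$ is trivialized by a Galois cover $Y$ with a single point $\eta'$ over $\eta$, at which it is unramified. The connected components of the preimage of a thin outer annulus of $D_x$ are the branches of $Y$ at $\eta'$ lying over $D_x$. They correspond equivariantly to the points over $x$ of the residue curve of $\eta'$ (cf. \cite[\S5]{BPR}). Hence the stabilizer of a component is an inertia group at $x$, and the sections of the germ are the inertia invariants.
\end{proof}

By the theorem of Katz and Gabber \cite[\S1.5]{KatzLG}, every representation $V$ of $I$ is the local representation at $\infty$ of a local system on $\G_{m,k}$ which is tame at $0$. We denote the resulting germ by $V^\dagger$. By Lemma \ref{lem:germ}, the functor $V\mapsto V^\dagger$ is fully faithful, and on any curve the germ of $\lambda^*L$ in $D_x$ is $V_x^\dagger$, where $V_x$ is the local representation of $L$. The functor commutes with tensor products. If $p\nmid m$, it takes induction from the tame extension of degree $m$ to direct image under the $m$-th power map $[m]$. Finally, a tame representation $Q$ of $I$ is a representation of $\varprojlim_{p\nmid m}\mu_m$, so it defines a local system $\sK_Q$ on $\G_{m,C^\circ}$, whose germ is $Q^\dagger$.

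\begin{sit}\label{sit:curve}
Let $\Sigma\subset X_0$ be a finite nonempty set of closed points and $j\colon U\to X_0$ the inclusion of its complement. Let $L$ be a local system on $U$ with local representations $V_x$ for $x\in\Sigma$.
\end{sit}

\begin{lem}\label{lem:glue}
In Situation \ref{sit:curve}, suppose that for each $x\in\Sigma$ we are given a finite set $S_x\subset D_x(C)$ and a local system $\sV_x$ on $D_x\smallsetminus S_x$ with germ $V_x^\dagger$. Then $\lambda^*L$ and the $\sV_x$ glue to a local system on $(X\smallsetminus\bigcup S_x)^{\an}$. If the coefficient ring is finite, this local system is algebraic.
\end{lem}

\begin{proof}
The set $\lambda^{-1}(U)\smallsetminus\{\eta\}$ is open in $X^{\an}$, so $\lambda^*L$ extends to the union of $\lambda^{-1}(U)$ and a thin outer annulus of each $D_x$. This union is open, and we glue along the annuli. The last assertion is L\"utkebohmert's theorem that in characteristic zero every finite \'etale cover of the analytification of a variety is algebraic \cite{Lut}.
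\end{proof}

The \emph{drop} of a constructible sheaf at a point is its generic rank minus the dimension of its stalk. The following criterion is a form of the semicontinuity theorem of Deligne and Laumon \cite{LauSwan}.

\begin{prop}\label{prop:count}
In Situation \ref{sit:curve}, let $\sF$ be a constructible $\F$-sheaf on $X$ with no nonzero sections of finite support. Assume that it restricts to $\lambda^*L$ on $\lambda^{-1}(U)$ and that its stalk at $c_x$ is zero for every $x\in\Sigma$. Let $d$ be the sum of its drops at the points other than the $c_x$. Then
\[
\sum_{x\in\Sigma}\sw(V_x)\leq d,
\]
and if equality holds then $R\Psi\sF=j_!L$.
\end{prop}

\begin{proof}
We have $R\Psi\sF_{|U}=L$. The stalk of $R\Psi\sF$ at $x\in\Sigma$ is the cohomology of $\sF$ on
\[
M_x:=\Spec\,\mathcal{O}^h_{\mathcal{X},x}[1/p].
\]
This scheme is a limit of affine curves over $C$, so its cohomology lies in degrees $0$ and $1$. It is integral and contains $c_x$. A section of $\sF$ on $M_x$ vanishes near $c_x$, hence generically, hence everywhere. Thus only $H^1$ remains, and we call its dimension $e_x$. Put $\chi_0:=\rk(L)\,\chi_c(U)$. We compute
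\begin{align*}
\chi_0-d&\overset{(i)}{=}\chi(X,\sF)\overset{(ii)}{=}\chi(X_0,R\Psi\sF)\overset{(iii)}{=}\chi_0-\sum_{x\in\Sigma}\big(\sw(V_x)+e_x\big),
\end{align*}
where (i) holds because $C$ has characteristic zero, (ii) is proper base change and (iii) is the Grothendieck--Ogg--Shafarevich formula. Both assertions follow.
\end{proof}

\section{The exponential sheaf}\label{sec:exp}

Fix an injective character $\psi\colon\mu_{p^\infty}(C)\to\F^\times$ and a primitive $p$-th root of unity $\zeta_p$, and put $\pi:=\zeta_p-1$. The logarithm $\{|w-1|<1\}\to\A^{1,\an}$ is a torsor under $\mu_{p^\infty}$. Up to normalization, the following sheaf is Ramero's \cite{Ramero}.

\begin{defi}[exponential sheaf]
For an analytic function $f$, we let $\sL(f)$ be the $\F$-local system of rank one obtained from the torsor $\log w=\pi f$ by means of $\psi$. For $N\geq1$, we let $\sL_N(f)$ be the sheaf obtained in the same way from the torsor $w^{p^N}=1+p^N\pi f$, extended by zero across the zeros of $1+p^N\pi f$.
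\end{defi}

Note that $\sL_N(f)$ is algebraic whenever $f$ is.

\begin{lem}\label{lem:exp}
\begin{enumerate}
\item We have $\sL(f+g)=\sL(f)\otimes\sL(g)$.
\item If $|f|<1$, then $\sL(f)$ is trivial. On $\D$ we have $\sL(y)=\lambda^*\AS(y)$, where $\AS$ is the Artin--Schreier sheaf of a nontrivial character of $\F_p$.
\item On a compact space, $\sL(f)\simeq\sL_N(f)$ for all large $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\log$ is a homomorphism. If $|f|<1$, then $\exp(\pi f)$ is a section of the torsor. Over $\D$ the torsor is induced from $w^p=\exp(p\pi y)$, and the substitution $w=1+\pi v$ turns this into an equation with reduction $v-v^p=y$. This proves (2). For (3), we have $\sL_N(f)=\sL(f_N)$ with $f_N:=\log(1+p^N\pi f)/p^N\pi$, and $f_N$ tends to $f$ uniformly.
\end{proof}

By a \emph{Kummer sheaf} we mean an algebraic $\F$-local system of rank one on $\G_{m,C}$. Its order may be divisible by $p$. For a polynomial $\Phi$, we write $M_\Phi(x)$ for the largest absolute value of a monomial of $\Phi$ at $x$. The next lemma says that there is no cohomology where the phase is large and far from stationary.

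\begin{lem}\label{lem:vanish}
Let $\sK$ be a Kummer sheaf and let $0<c\leq1$. Let $\epsilon\in|C^\times|$ be such that $\epsilon<c$ and $\sK$ is trivial on the group $H:=\{1+u: |u|\leq\epsilon\}$. Over any complete algebraically closed extension of $C$, let $\Phi$ be a polynomial and let $Z\subseteq\G_m^{\an}$ be an $H$-stable analytic domain on which
\[
|x\Phi'(x)|\geq c\,M_\Phi(x)\qquad\text{and}\qquad M_\Phi(x)\geq (c\epsilon)^{-1}.
\]
Then $R\Gamma_c(Z,\sL(\Phi)\otimes\sK)=0$.
\end{lem}

\begin{proof}
We use the following remark twice. Suppose that a group $H'$ which is isomorphic to a closed disc acts on a space $Z'$, with action map $m\colon H'\times Z'\to Z'$. The map $m$ is isomorphic to the projection and the disc is acyclic, so $R\Gamma_c(Z',\sE)=R\Gamma_c(H'\times Z',m^*\sE)$ for every sheaf $\sE$. Projecting to $Z'$, we see that this vanishes if the pullback of $\sE$ under every geometric orbit map $H'\to Z'$ has no cohomology.

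By \eqref{eq:tube} we have $R\Gamma(\D,\sL(y))=R\Gamma(\A^1_k,\AS(y))=0$. Letting $\D$ act by translations, we deduce that $\sL(y)$ has no cohomology on any closed disc of radius at least $1$.

Now let $x$ be a geometric point of $Z$. We have
\[
\Phi(x(1+u))=\Phi(x)+x\Phi'(x)u+\sum_{i\geq2}a_iu^i\qquad\text{with }|a_i|\leq M_\Phi(x).
\]
Since $\epsilon<c$, this polynomial maps $\{|u|\leq\epsilon\}$ isomorphically onto a closed disc of radius $|x\Phi'(x)|\epsilon\geq1$. The pullback of $\sK$ to the orbit is trivial, so the remark applies.
\end{proof}

\begin{rem}\label{rem:wall}
Let $f$ be a nonconstant polynomial. By Lemma \ref{lem:vanish} there is an $R$ such that $\sL(f)\otimes\sK$ has no compactly supported cohomology on $\{|x|\in J\}$, for any interval $J\subseteq[R,\infty)$. We call a circle $\{|y|=R\}$ on which a sheaf $\sE$ has no cohomology a \emph{wall} for $\sE$. A wall gives a decomposition
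\[
R\Gamma_c(\A^{1,\an},\sE)=R\Gamma_c(\{|y|<R\},\sE)\oplus R\Gamma_c(\{|y|>R\},\sE).
\]
The same holds for $Rq_!$ in a family $q$, if the circle is a wall in every geometric fibre.
\end{rem}

We now produce enough characters. The polynomial in the proof occurs in \cite{Matsuda} and \cite{Pulita}.

\begin{prop}\label{prop:char}
For every $n\geq1$ there is a polynomial $f$ of degree $n$ such that $\sL(f)_{|\D}=\lambda^*\chi$, where $\chi$ is a character of $\pi_1(\A^1_k)$ of $p$-power order with Swan conductor $n$ at $\infty$.
\end{prop}

\begin{proof}
Write $n=bp^m$ with $p\nmid b$, and choose $\zeta$ with $\zeta^{p^m}=\zeta_p$. Put
\[
e(z):=\sum_{i=0}^m(\zeta^{p^i}-1)\frac{z^{p^i}}{p^i}\qquad\text{and}\qquad f(y):=\pi^{-1}e(y^b).
\]
We first show that $\sL(e/\pi)$ is trivial on the residue disc of each $z_0\in C^\circ$. Let $(P_0,P_1,\ldots)$ be the Witt vector $[z]-[z_0]$ over $C^\circ[z]$. Its components are divisible by $z-z_0$, so $|P_h|<1$ on the residue disc. Moreover $z^{p^i}-z_0^{p^i}=\sum_{h\leq i}p^hP_h^{p^{i-h}}$. If $E$ denotes the Artin--Hasse exponential, which has integral coefficients, this gives
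\[
e(z)-e(z_0)=\sum_{h=0}^m\sum_{i=h}^m(\zeta^{p^i}-1)\frac{P_h^{p^{i-h}}}{p^{i-h}}=\log\prod_{h=0}^m\frac{E(\zeta^{p^h}P_h)}{E(P_h)},
\]
as required.

Let $Y\to\D$ be the connected cyclic cover defined by $\sL(e/\pi)$. The formal fibres of the affinoid $Y$ are connected by \cite[Satz 6.1]{Bosch}. Since $Y$ splits over every residue disc, the Galois group acts freely on the closed points of the reduction of $Y$. Hence $\mathcal{O}(Y)^\circ$ is finite \'etale over $C^\circ\langle z\rangle$. Pulling back by $z=y^b$, we get $\sL(f)_{|\D}=\lambda^*\chi$ for a character $\chi$ of $p$-power order.

Proposition \ref{prop:count}, applied to $\sL_N(f)$ for large $N$, shows that $\sw(\chi)\leq n$. On the other hand $|p^mf-y^n|<1$ on $\D$. Thus $\chi^{p^m}=\AS(y^n)\simeq\AS(y^b)$, which has Swan conductor $b$. In equal characteristic the upper breaks of a cyclic $p$-extension satisfy $u_{i+1}\geq pu_i$. Therefore $\sw(\chi)\geq p^mb=n$.
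\end{proof}

\begin{cor}\label{cor:untwist}
Let $V$ be a $\Ql$-representation of $I$ which is irreducible on $P$ and whose slope is an integer $n\geq1$. Then $f$ and $\chi$ in Proposition \ref{prop:char} can be chosen so that $V\otimes\chi^{-1}$ has slope less than $n$. Here $\chi$ is identified with its Teichm\"uller lift.
\end{cor}

\begin{proof}
The graded piece $I^n/I^{n+}$ of the upper filtration is central in $P/I^{n+}$, so it acts on $V$ through a nontrivial character. The refined Swan conductor embeds the characters of $I^n/I^{n+}$ into the line $k\cdot y^n\,d\log y$, compatibly with automorphisms of the local field \cite[Corollary 1.25]{Saito}. Hence the substitutions $y\mapsto cy$ with $|c|=1$ permute the nontrivial characters transitively. After such a substitution in $f$, the group $I^n$ acts trivially on $V\otimes\chi^{-1}$.
\end{proof}

\section{Exponential models}\label{sec:models}

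We recall the structure of representations of $I$ (cf. \cite[1.14]{KatzGKM}). An irreducible $\Ql$-representation of $P$ has $p$-power dimension. Its stabilizer is the subgroup $I_m\subseteq I$ of some index $m$ prime to $p$, and the representation extends to $I_m$. We identify $I_m$ with $I$ by means of the coordinate $y^{1/m}$. Every irreducible $\Ql$-representation $V$ of $I$ has the form $\Ind_{I_m}^I\tau$ for such an extension $\tau$, and $\sw(V)=\sw(\tau)$. In particular $V_{|P}$ is multiplicity free, and its constituents are permuted transitively. It follows that the reduction $\overline{V}$ modulo $\ell$ is irreducible and does not depend on a lattice.

\begin{defi}[exponential model]
Let $V$ be an irreducible $\Ql$-representation of $I$ of rank $r$ and Swan conductor $s$. An \emph{exponential model} of $V$ is an $\F$-local system $\sV$ on $B$ such that
\begin{enumerate}
\item the germ of $\sV$ is $\overline{V}^\dagger$, and
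\item on $\{|y|>R_0\}$, for some $R_0$, we have $\sV\simeq[r]_*(\sL(f)\otimes\sK)$, where $f$ is a polynomial of degree $s$ and $\sK$ is a Kummer sheaf.
\end{enumerate}
\end{defi}

Nothing is required between the two ends of $B$. The integer $r$ may be divisible by $p$, and condition (2) does not force $V$ to be induced. A tame character $Q$ has the exponential model $\sK_{\overline{Q}}$.

\begin{lem}\label{lem:ops}
\begin{enumerate}
\item If $V=\Ind_{I_m}^I\tau$ is irreducible and $\tau$ has an exponential model, then so does $V$.
\item In the setting of Corollary \ref{cor:untwist}, if $V\otimes\chi^{-1}$ has an exponential model, then so does $V$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply $[m]_*$ to a model of $\tau$. For (2), let $r$ be the rank of $V$, and let $\sV_1$ be a model of $V\otimes\chi^{-1}$ with data $(f_1,\sK)$. Then $\sV_1\otimes\sL(f)$ has germ $\overline{V}^\dagger$. Near $\infty$ it is $[r]_*(\sL(f_1(x)+f(x^r))\otimes\sK)$ by the projection formula. Since $\deg f_1<nr$, the new polynomial has degree $nr=\sw(V)$.
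\end{proof}

\begin{sit}\label{sit:model}
Let $W$ be an irreducible $\Ql$-representation of $I$ of rank $n$ and Swan conductor $s\geq1$. Suppose that it has an exponential model, equal to $[n]_*(\sL(f)\otimes\sK)$ on $\{|y|>R_0\}$. Let $G$ be the Katz--Gabber extension to $\G_{m,k}$ of a lattice in $W$, and let $\overline{G}$ be its reduction modulo $\ell$. By Lemma \ref{lem:glue}, we can glue the model on $B$, the sheaf $\lambda^*\overline{G}$ on $\{|y|=1\}$ and a tame sheaf $\sK_Q$ on $\{0<|y|<1\}$. We denote by $\sG$ the extension by zero of the result to $\A^{1,\an}$.
\end{sit}

The sheaf $\sG$ is not algebraic, but it agrees with an algebraic sheaf on any given disc. The construction is a form of the deformation of Artin--Schreier to Kummer \cite{SOS}.

\begin{prop}\label{prop:trunc}
In Situation \ref{sit:model}, for every $R>\max(R_0,1)$ there is a constructible $\F$-sheaf $\sG_R$ on $\A^1_C$ with the following properties.
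\begin{enumerate}
\item It is isomorphic to $\sG$ on $\{|y|\leq R\}$.
\item On $\G_m$ it is the direct image of a local system on the complement of a finite set $S\subset\{|y|>R\}$. The local monodromy groups at $S$ are $p$-groups, and the drops at $S$ add up to $s$.
\item After extension by zero to $\mathbb{P}^1$, we have $R\Psi\sG_R=j_!\overline{G}$. In particular $R\Gamma_c(\A^1,\sG_R)$ is concentrated in degree $1$ and has dimension $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $R'>R$. For large $N$ the $s$ zeros of $1+p^N\pi f$ are simple and lie in $\{|x|^n>R'\}$, and $\sL(f)\simeq\sL_N(f)$ on $\{|x|^n\leq R'\}$. We glue $\sG$ on $\{|y|<R'\}$ to $[n]_*(\sL_N(f)\otimes\sK)$ on $\{|y|>R\}$. The result is defined over a finite field, so it is algebraic by Lemma \ref{lem:glue}. Properties (1) and (2) are clear, because $[n]$ is finite \'etale and $\sL_N(f)$ has drop $1$ at each of the $s$ zeros. The first assertion of (3) is then the case of equality in Proposition \ref{prop:count}. The second follows from the Grothendieck--Ogg--Shafarevich formula, since $\overline{W}$ has no coinvariants.
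\end{proof}

\section{The Fourier transform}\label{sec:fourier}

In this section we show that exponential models always exist. We use Laumon's local Fourier transform $\mathcal{F}^{(\infty,0)}$, taken with respect to the Teichm\"uller lift of $\AS$. We need the following two facts \cite[\S2.3.2 and Th\'eor\`eme 2.4.3]{LauFT}.
\begin{enumerate}
\item[(F1)] The functor $\mathcal{F}^{(\infty,0)}$ is an equivalence from the $\Ql$-representations of $I$ with slopes less than $1$ to the $\Ql$-representations of the Galois group of $k((t))$. It sends a representation of rank $n$ and Swan conductor $s$ to one of rank $n-s$ and Swan conductor $s$.
\item[(F2)] Let $G$ be a local system on $\G_{m,k}$ whose local representation $W$ at $\infty$ has all slopes in $(0,1)$. Let $T$ be the sheaf $t\mapsto H^1_c(\G_m,G\otimes\AS(ty))$. Then the local representation of $T$ at $t=0$ is an extension of $\mathcal{F}^{(\infty,0)}W$ by a trivial representation.
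\end{enumerate}
We regard $\mathcal{F}^{(\infty,0)}W$ as a representation of $I$ by means of the coordinate $t^{-1}$.

\begin{thm}\label{thm:fourier}
In Situation \ref{sit:model}, assume that $s<n$. Then $V:=\mathcal{F}^{(\infty,0)}W$ has an exponential model.
\end{thm}

Put $r:=n-s$ and $\D^*:=\{0<|t|\leq1\}$. Let $q\colon\A^{1,\an}\times\D^*\to\D^*$ be the projection, and put
\[
\sE:=\sG\otimes\sL(ty)\qquad\text{and}\qquad\sT:=Rq_!\sE[1].
\]
For $|y|>R_0$ the fibre of $\sE$ over $t$ is
\[
\sE_t=[n]_*(\sL(\Phi_t)\otimes\sK),\qquad\text{where }\Phi_t(x):=f(x)+tx^n.
\]
The model will be a subsheaf of $\sT$. We first show that $\sT$ is a local system. Stationary phase near $t=0$ bounds its rank from above, and reduction to the special fibre bounds it from below. The two bounds agree, and this identifies $\sT$ at both ends.

\begin{lem}\label{lem:lisse}
The complex $\sT$ is a local system on $\D^*$, placed in degree $0$.
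\end{lem}

\begin{proof}
It suffices to work over an annulus $\{\rho\leq|t|\leq1\}$. If $R$ is large, then for $|x|^n\geq R$ we have $M_{\Phi_t}(x)=|tx^n|$ and $|x\Phi_t'(x)|=|ntx^n|$. By Lemma \ref{lem:vanish}, the functor $Rq_!$ kills the restrictions of $\sE$ to $\{|y|\geq R\}$ and to $\{|y|=R\}$. So $\sT[-1]$ is the direct image with compact supports of $\sE_{|\{|y|<R\}}$. For large $N$ the algebraic sheaf
\[
\sE':=\sG_R\otimes\sL_N(ty)
\]
agrees with $\sE$ where $|y|\leq R$. By Remark \ref{rem:wall}, it follows that $\sT[-1]$ is a direct summand of $Rq_!\sE'$.

The singularities of $\sE'$ lie on the constant sections $S\cup\{0,\infty\}$ and on the section $y=-(p^N\pi t)^{-1}$. For large $N$ these sections are disjoint over $\D^*$. As we are in characteristic zero, the cohomology sheaves of $Rq_!\sE'$ are local systems wherever the sections are disjoint \cite{LauSwan}. They vanish in degree $0$ because the fibres of $\sE'$ have no sections of finite support. They vanish in degree $2$ because the monodromy around the last section is a nontrivial scalar. A direct summand of a local system is a local system, and the lemma follows.
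\end{proof}

\begin{lem}\label{lem:phase}
On a small punctured disc around $t=0$ we have $\sT=\sT_0\oplus\sT_1$, with the following properties.
\begin{enumerate}
\item The sheaf $\sT_0$ is constant of rank at most $s$.
\item The sheaf $\sT_1$ comes from cohomology with compact supports in $B$. It is either zero or, in the coordinate $t^{-1}$, of the form $[r]_*(\sL(g)\otimes\sK')$, where $\deg g=s$ and $\sK'$ is a Kummer sheaf.
\end{enumerate}
\end{lem}

\begin{proof}
Let $ax^s$ be the leading term of $f$. We have
\[
x\Phi_t'(x)=nx^n(t-\theta(x)),\qquad\text{where}\quad\theta(x):=-\frac{f'(x)}{nx^{n-1}}=-\frac{sa}{n}x^{-r}(1+O(x^{-1})).
\]
Extracting an $r$-th root, we obtain a coordinate $\xi=bx(1+O(x^{-1}))$ near $\infty$ with $\theta=\xi^{-r}$. Expanding at a critical point gives
\begin{equation}\label{eq:taylor}
\Phi_{\theta(x)}(x(1+u))=g_0(x)+\gamma x^su^2(1+h).
\end{equation}
Here $g_0:=f-xf'/n$ has degree $s$, the constant $\gamma:=as(s-n)/2$ is nonzero, and $h$ is a polynomial in $u$ and $x^{-1}$ without constant term.

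Choose $\delta<1$ in $|C^\times|$ so small that the following hold.
\begin{itemize}
\item Distinct $r$-th roots of unity are at distance greater than $\delta$.
\item The sheaf $\sK$ is trivial on $\{1+u:|u|\leq\delta\}$.
\item For large $|x|$, the map $u\mapsto v:=u\sqrt{1+h}$ is an automorphism of $\{|u|<\delta\}$.
\end{itemize}
Put $c:=|ns|\delta^r$ and fix $\epsilon<c$ in $|C^\times|$. Next choose $R_1>\max(R_0,1)$ so large that, on $\{|x|^n\geq R_1\}$, the last condition above holds, the map $x\mapsto\xi/b$ is an isometry preserving absolute values, $M_f(x)=|ax^s|\geq(c\epsilon)^{-1}$ and $|xf'(x)|=|sax^s|$. From now on $|t|$ is small in terms of $R_1$.

The sheaf $\sL(ty)$ is then trivial for $|y|\leq R_1$, and $\{|y|=R_1\}$ is a wall. This gives the decomposition, with $\sT_0$ coming from $\{|y|<R_1\}$ and $\sT_1$ from $\{|y|>R_1\}$. The sheaf $\sT_0$ is constant with value $H^1_c(\{|y|<R_1\},\sG)$. By Remark \ref{rem:wall} this is a direct summand of $H^1_c(\A^1,\sG_{R_1})$, so (1) follows from Proposition \ref{prop:trunc}(3).

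We turn to $\sT_1$. For a geometric point $t$, let $x_1,\ldots,x_r$ be the solutions of $\theta(x)=t$ in $\{|x|^n>R_1\}$, with $\xi$-coordinates $\xi_1,\ldots,\xi_r$. The discs $\{|x/x_i-1|<\delta\}$ are disjoint. Outside them we have $|\xi-\xi_i|\geq\delta\max(|\xi|,|\xi_i|)$ for every $i$. Taking the product over $i$, we get $|t-\theta(x)|\geq\delta^r\max(|t|,|\theta(x)|)$, and therefore
\[
|x\Phi_t'(x)|\geq c\,M_{\Phi_t}(x).
\]
By Lemma \ref{lem:vanish} the complement of the discs does not contribute to $\sT_1$. As $t$ varies, the union of the discs is the isomorphic image of $\{|x|\text{ large}\}\times\{|u|<\delta\}$ under $(x,u)\mapsto(x(1+u),\theta(x))$. Hence \eqref{eq:taylor} gives
\[
\sT_1[-1]=\theta_*\big(\sL(g_0)\otimes\sK\otimes\sH\big),\qquad\text{where }\sH:=R\mathrm{pr}_!\,\sL(\gamma x^sv^2)
\]
and $\mathrm{pr}$ is the projection with fibre $\{|v|<\delta\}$.

After adjoining $\sqrt{x}$, the function $w:=\sqrt{\gamma x^s}\,v$ identifies the fibres of $\mathrm{pr}$ with large open discs in the $w$-line. By Remark \ref{rem:wall}, the complex $\sH$ then becomes constant with value $R\Gamma_c(\A^{1,\an},\sL(w^2))$. By the same remark, this value is a direct summand of $R\Gamma_c(\A^1,\sL_N(w^2))$ for large $N$, which has dimension one and lies in degree $1$. So $\sH[1]$ is either zero or a Kummer sheaf.

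Finally we pass from $x$ to $\xi$. For large $|x|$ this does not change Kummer sheaves, and $g_0(x)=g(\xi)+O(\xi^{-1})$ for a polynomial $g$ of degree $s$. Thus $\sL(g_0)=\sL(g)$ near $\infty$. Since $t^{-1}=\xi^r$, this proves (2).
\end{proof}

\begin{lem}\label{lem:surj}
For every geometric point $t$ of $\D^*$, the restriction map $\sT_t\to H^1(\D,\sE_t)$ is surjective.
\end{lem}

\begin{proof}
The cokernel embeds in $H^2_c(B,\sE_t)$, whose dual is $H^0(B,\sE_t^\vee(1))$. By Lemma \ref{lem:vanish}, the local system $\sE_t^\vee$ has no nonzero sections on a large circle. As $B$ is connected, it has none on $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Let $\overline{\eta}$ be a geometric point over the Gauss point of $\D^*$. Its residue field is an algebraic closure $k'$ of $k(t)$. Let $T$ be as in (F2) and let $\overline{T}$ be its reduction modulo $\ell$. We have Galois equivariant identifications
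\begin{align*}
H^1(\D,\sE_{\overline{\eta}})&\overset{(i)}{=}H^1(\A^1_{k'},j_!\overline{G}\otimes\AS(ty))\\
&\overset{(ii)}{=}H^1_c(\G_{m,k'},\overline{G}\otimes\AS(ty))\\
&\overset{(iii)}{=}\overline{T}_{k'}.
\end{align*}
Here (i) follows from \eqref{eq:tube}, Lemma \ref{lem:exp}(2) and Proposition \ref{prop:trunc}(3), whose proof is unaffected by extending $C$. Equality (ii) holds because all slopes of $\overline{G}\otimes\AS(ty)$ at $\infty$ equal $1$. Equality (iii) holds because this sheaf has compactly supported cohomology only in degree $1$. The last space has dimension $n$ by the Grothendieck--Ogg--Shafarevich formula.

Lemma \ref{lem:surj} now gives $\rk\sT\geq n$, whereas Lemma \ref{lem:phase} gives $\rk\sT\leq s+r=n$. Hence $\sT_1\neq0$ and $\sT_{\overline{\eta}}=\overline{T}_{k'}$. The representation $V$ is irreducible with $\sw(V)=s>0$, so $V^P=0$. By (F2) it follows that $\overline{V}^\dagger$ is a direct summand of the germ of $\sT$ at the outer end of $\{0<|t|<1\}$.

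The sheaf $\sL(ty)$ is trivial on $\D\times\{|t|<1\}$. So over $\{0<|t|<1\}$, restriction to $\D$ is a morphism from $\sT$ to the constant sheaf with value
\[
H^1(\D,\sG)=H^1(\A^1_k,j_!\overline{G}),
\]
which has dimension $s$. This morphism is surjective by Lemma \ref{lem:surj}, so its kernel $\sV$ is a local system of rank $r$. By Lemma \ref{lem:germ} there is no nonzero morphism from $\overline{V}^\dagger$ to a constant germ. Thus the germ of $\sV$ contains $\overline{V}^\dagger$, and they are equal because both have rank $r$. Near $t=0$ the sheaf $\sV$ contains $\sT_1$, since classes supported in $B$ restrict to zero on $\D$. These are again equal by rank. Therefore $\sV$ is an exponential model of $V$.
\end{proof}

\begin{cor}\label{cor:exist}
Every irreducible $\Ql$-representation $V$ of $I$ has an exponential model.
\end{cor}

\begin{proof}
We argue by induction on the $p$-adic valuation $e$ of the rank. By Lemma \ref{lem:ops}(1) we may assume that $V$ is irreducible on $P$, and so has rank $p^e$. Among such representations we use a second induction on $s=\sw(V)$.

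If $s=0$, then $V$ is a tame character and has a model. If $s>0$ and $p^e\mid s$, the slope is an integer. Corollary \ref{cor:untwist} and Lemma \ref{lem:ops}(2) then reduce us to a smaller value of $s$. Suppose finally that $p^e\nmid s$. By (F1) we have $V=\mathcal{F}^{(\infty,0)}W$ for an irreducible $W$ of rank $p^e+s$ and Swan conductor $s$. The valuation of this rank is less than $e$. Hence $W$ has a model, and Theorem \ref{thm:fourier} applies.
\end{proof}

\section{The lifting theorem}\label{sec:lifting}

We return to an arbitrary smooth proper connected curve $\mathcal{X}$ over $C^\circ$.

\begin{thm}\label{thm:main}
Let $\Lambda$ be $\overline{\F}_\ell$ or $\Ql$. For every $K\in D^b_c(X_0,\Lambda)$ there exists $\sM\in D^b_c(X,\Lambda)$ such that
\[
R\Psi\sM\simeq K.
\]
If $K$ is a sheaf (resp. a perverse sheaf), then $\sM$ can be chosen to be a sheaf (resp. a perverse sheaf).
\end{thm}

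The plan is to fill in each bad residue disc with the sheaves of Proposition \ref{prop:trunc} and then to apply Proposition \ref{prop:count}. For this we must allow reducible representations and $\ell$-adic coefficients. Let $A$ be either a finite extension of $\F_\ell$ or the ring of integers of a finite extension of $\mathbb{Q}_\ell$.

\begin{prop}\label{prop:local}
Let $V$ be a representation of $I$ on a finite free $A$-module. After enlarging $A$, there exist a finite set $S\subset B(C)$ and an $A$-local system $\sV$ on $B\smallsetminus S$ such that
\begin{enumerate}
\item the germ of $\sV$ is $V^\dagger$,
\item the local monodromy groups at $S$ are finite $p$-groups, and the coranks of their invariants add up to $\sw(V)$, and
\item $\sK_{V^P}$ is a direct summand of $\sV$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau$ be a $\Ql$-representation of $I$ whose restriction to $P$ is irreducible and nontrivial. Corollary \ref{cor:exist} and Proposition \ref{prop:trunc} give an algebraic local system $\sG_R$ on some $\G_m\smallsetminus S$ which satisfies (1) and (2) for $\overline{\tau}$. If $A$ is finite, we enlarge it so that $\sG_R$ is defined over $A$, and put $\sV_\tau:=\sG_R$ and $\tau_A:=\overline{\tau}$.

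If $A$ is $\ell$-adic, we deform $\sG_R$. Since $C$ has characteristic zero, $\pi_1(\G_m\smallsetminus S)$ is a free profinite group on suitable generators of inertia at $0$ and at the points of $S$. The generators at $S$ act by matrices of $p$-power order. After enlarging $A$, we lift these to matrices of the same order over $A$, which preserves the rank of the invariants. We lift the generator at $0$ arbitrarily. This gives an $A$-local system $\sV_\tau$. Modulo each power of $\ell$, its restriction to $\{|y|=1\}$ is a successive extension of copies of $\lambda^*\overline{G}$. By \eqref{eq:tube} and the five lemma it is therefore the pullback of its nearby cycles, which form a local system. So the germ of $\sV_\tau$ is $\tau_A^\dagger$ for some lift $\tau_A$ of $\overline{\tau}$. As $P$ is a pro-$p$ group, $\tau_A$ is a lattice in an extension of $\tau_{|P}$ to $I$.

We now decompose $V$ into isotypic components under $P$. After enlarging $A$, we obtain
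\[
V=V^P\oplus\bigoplus_\tau\Ind_{I_m}^I(\tau_A\otimes Q_\tau),\qquad Q_\tau:=\Hom_P(\tau_A,V).
\]
There is one summand for each $I$-orbit of nontrivial irreducible representations of $P$ occurring in $V$, the group $I_m$ is the stabilizer of a member of the orbit, and $Q_\tau$ is a tame representation of $I_m$. Put
\[
\sV:=\sK_{V^P}\oplus\bigoplus_\tau\,[m]_*(\sV_\tau\otimes\sK_{Q_\tau}).
\]
Properties (1) and (3) hold by construction. The maps $[m]$ are finite \'etale and the $\sK_Q$ are local systems on all of $B$. So the local monodromy groups are $p$-groups, and the coranks add up to $\sum_\tau\rk(Q_\tau)\sw(\tau)=\sw(V)$.
\end{proof}

\begin{cor}\label{cor:lisse}
In Situation \ref{sit:curve}, with coefficients in $\Lambda$, there is a constructible sheaf $\sF$ on $X$ with $R\Psi\sF=j_!L$.
\end{cor}

\begin{proof}
Choose a model of $L$ over some $A$ and apply Proposition \ref{prop:local} to each $V_x$. Lemma \ref{lem:glue} gives an algebraic $A$-local system on a dense open subset of $X$. Let $\sF$ be its extension by zero at the centres $c_x$ and by direct image at the remaining points. The local monodromy groups at the latter are $p$-groups, so $\sF$ is flat and its formation commutes with reduction modulo the maximal ideal of $A$. The reduction satisfies the equality in Proposition \ref{prop:count}. By Nakayama's lemma, $R\Psi\sF$ vanishes on $\Sigma$. By \eqref{eq:tube}, it equals $L$ on $U$.
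\end{proof}

To prescribe the stalks at $\Sigma$, we need to know that the summand in Proposition \ref{prop:local}(3) is already present on the scheme $M_x$ from the proof of Proposition \ref{prop:count}.

\begin{lem}\label{lem:milnor}
Let $X'\subseteq X$ be a dense open subset and $x\in X_0$ a closed point. Two local systems on $X'$ have the same morphisms over $M_x\times_XX'$ as over $D_x\cap X'^{\an}$.
\end{lem}

\begin{proof}
We may assume that the coefficient ring is finite. Let $Y\to X$ be a finite Galois cover of smooth curves which is \'etale over $X'$ and trivializes both local systems. Removing finitely many points does not affect connectedness, so it suffices to show that the preimages of $M_x$ and of $D_x$ in $Y$ have the same connected components. As $C$ is algebraically closed, the normalization $\mathcal{Y}$ of $\mathcal{X}$ in $Y$ is finite over $\mathcal{X}$ and has reduced special fibre. The components over $M_x$ correspond to the points of $\mathcal{Y}$ over $x$, because the henselizations of $\mathcal{Y}$ are normal. The components over $D_x$ correspond to the same points by \cite[Satz 6.1]{Bosch}.
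\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\Sigma\neq\emptyset$ such that the cohomology sheaves of $K$ restrict to local systems $L_a$ on $U$. Since $U$ has cohomological dimension one, we have $j^*K\simeq\bigoplus_aL_a[-a]$. Let $\sF_a$ be the lift of $j_!L_a$ constructed in Corollary \ref{cor:lisse}, and put $\sF:=\bigoplus_a\sF_a[-a]$. Writing $i_x$ for the inclusion of $x$, the complex $K$ is the cone of a morphism
\[
\partial\colon\bigoplus_{x\in\Sigma}i_{x*}K_x[-1]\to j_!j^*K=R\Psi\sF.
\]
We also have $i_{x*}K_x=R\Psi(c_{x*}K_x)$. So it is enough to show that $\partial$ is induced by a morphism $\bigoplus c_{x*}K_x[-1]\to\sF$, whose cone we may then take for $\sM$. For this it suffices to prove that the map
\begin{equation}\label{eq:costalk}
c_x^!\sF_a\to i_x^!R\Psi\sF_a
\end{equation}
induced by $R\Psi$ is an isomorphism for all $a$ and $x$.

The map \eqref{eq:costalk} depends only on the restriction of $\sF_a$ to $M_x$. Let $V$ be the local representation of $L_a$ at $x$. By Proposition \ref{prop:local}(3) and Lemma \ref{lem:milnor}, this restriction is a direct sum $\sF^t\oplus\sF^w$, where $\sF^t$ is the extension by zero of $\sK_{V^P}$. Now $\sK_{V^P}$ is a local system on the complement of a section of $\mathcal{X}$ near $x$, and it is tame along that section. By Abhyankar's lemma (cf. \cite[Th. finitude, Appendice]{SGA45}), the complex $R\Psi\sF^t$ is the extension by zero of $V^P$, and \eqref{eq:costalk} is an isomorphism for $\sF^t$. Indeed both sides compute the cohomology of the tame inertia group with values in $V^P$, shifted by one. It follows that $R\Psi\sF^w$ is the extension by zero of $V/V^P$. The latter has no $P$-invariants, so $i_x^!R\Psi\sF^w=0$.

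It remains to consider $c_x^!\sF^w$, which need not vanish. What we have shown is that \eqref{eq:costalk} restricts to an isomorphism on the direct summand $c_x^!\sF^t$. In particular it is surjective on cohomology, and this weaker statement is all that is needed to lift $\partial$. This proves the first assertion.

If $K$ is a sheaf, then $\sM$ is an extension of $\bigoplus c_{x*}K_x$ by $\sF_0$, and hence a sheaf. If $K$ is perverse, we may replace $\sM$ by ${}^pH^0(\sM)$, because $R\Psi$ is perverse $t$-exact (cf. \cite[\S6]{HS}).
\end{proof}

\begin{rem}
Proposition \ref{prop:count} shows that the total corank in Proposition \ref{prop:local}(2) is the smallest possible. The theorem is consistent with the obstructions of \cite{Bertin} and \cite{CGH} because our lifts are not compatible with tensor products and may have larger monodromy groups than the sheaves they lift. For example, the direct image of the constant sheaf under a Galois cover always lifts as a sheaf, but the lift need not be the direct image of the constant sheaf under a Galois cover.
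\end{rem}

\end{document}
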